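\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{amscd}
\usepackage{hyperref}

\title[Failure of effective freeness and very ampleness]
{Failure of effective freeness and very ampleness in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the effective very ampleness theorem of Koll\'ar and the
effective base point free theorem of Fujino are false in every
characteristic $p>0$. There is no uniform pluricanonical embedding for
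canonical models of dimension $2p+1$ and Cartier index dividing $p$.
On log canonical fourfolds, no bounded multiple of an ample adjoint divisor
need be free, and the exponent in $p$-power freeness takes every positive
value.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic question on a nef divisor is which of its multiples are base point
free. For adjoint divisors in characteristic zero, there is an answer which
depends only on the dimension.

\begin{thm}\label{intro-zero}
Let $(X,\Delta)$ be an $n$-dimensional projective log canonical pair over an
algebraically closed field of characteristic zero. Let $L$ be a nef Cartier
divisor such that $L-(K_X+\Delta)$ is ample. Then the following hold for
positive integers $m_1,m_2,m_3$ depending only on $n$.
\begin{enumerate}
\item $mL$ is free for all $m\gg0$ \textup{(\cite{Amb03}, \cite{Fuj11})}.
\item $m_1L$ is free \textup{(\cite{Kol93}, \cite{Fuj09})}.
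\item If $L$ is ample, then $mL$ is free for all $m\geq m_2$
\textup{(\cite{AS95}, \cite{Fuj10})}.
\item If $L$ is ample, then $m_3L$ is very ample
\textup{(\cite{Kol93}, \cite{Fuj17})}.
\end{enumerate}
\end{thm}

For klt pairs, (1) is the theorem of Kawamata and Shokurov. Tanaka showed that
its relative version fails for klt threefolds in characteristics two and
three \cite{Tan20}. He then conjectured that, for klt pairs in characteristic
$p$, the divisor $L$ is \emph{$p$-power free}, i.e.\ $p^eL$ is free for some
$e$. He proved this for threefolds when $p>5$ and $L\not\equiv0$
\cite[Conjecture 1.5, Theorem 1.7]{Tan19}.

This leaves two natural hopes. The first is that the factor $p^e$ can be
dropped when $p$ is large compared with the dimension. For the threefolds
just mentioned, this is true \cite{Ber21}, \cite{ABL22}. The second is that
the uniform statements (2)--(4) survive if the constants are allowed to depend
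on $p$. For instance, $5K_X$ is very ample on any canonical surface
\cite{Eke88}, and there are uniform bounds for klt surfaces of given Cartier
index when $p>5$ \cite{Wit17}.

In this note, we prove that each of the four assertions of
Theorem \ref{intro-zero} fails in every positive characteristic, even if the
constants may depend on $p$. We fix an algebraically closed field $k$ of
characteristic $p>0$. Our first result is that (4) fails already for the
pluricanonical systems of canonical models.

\begin{thm}[Theorem \ref{t-pluri}]\label{intro-pluri}
Let $n\geq 2p+1$ and $M\geq1$ be integers. Then there is an $n$-dimensional
projective variety $X$ over $k$ with canonical singularities such that
\begin{enumerate}
\item $K_X$ is ample and $pK_X$ is Cartier, and
\item $mK_X$ is not very ample for any $1\leq m\leq M$.
\end{enumerate}
If klt singularities are allowed, then the same holds for $n\geq p+2$.
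\end{thm}

In particular, the degrees of generators of a canonical ring are not bounded
in terms of the dimension, the characteristic and the Cartier index of the
canonical model (Remark \ref{r-generators}). Assertion (3) fails for the same
singularities.

\begin{thm}[Theorem \ref{t-klt}]\label{intro-klt}
Let $n\geq p+2$ and $M\geq1$ be integers. Then there are an $n$-dimensional
projective klt variety $X$ over $k$ and an ample Cartier divisor $A$ such that
$A-K_X$ is ample and, for $1\leq m\leq M$,
\begin{enumerate}
\item $mA$ is not very ample, and
\item $mA$ is not free unless $p$ divides $m$.
\end{enumerate}
If $n\geq2p+1$, then $X$ can be taken to be canonical.
\end{thm}

For log canonical singularities, all of (1)--(4) fail in dimension four,
however large $p$ is.

\begin{thm}[Theorem \ref{t-lc}]\label{intro-lc}
For any $e\geq1$, there is a projective log canonical fourfold $X$ over $k$
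with the following properties.
\begin{enumerate}
\item There is an ample Cartier divisor $A$ such that $A-K_X$ is ample and
$mA$ is not free for any $0<m<p^e$.
\item There is a nef and big Cartier divisor $L$ such that $L-K_X$ is ample
and, for $m>0$,
\[
mL\text{ is free}\quad\Longleftrightarrow\quad p^e\mid m.
\]
\item There are a contraction $f:X\to W$ to a normal projective surface and a
Cartier divisor $P\equiv_f0$ such that $-K_X$ is $f$-ample,
$R^1f_*\MO_X\neq0$, and $mP$ is $f$-free exactly when $p^e\mid m$.
\end{enumerate}
\end{thm}

Thus an extension of Tanaka's conjecture to log canonical pairs needs the
factor $p^e$ in every characteristic, and $e$ cannot be bounded in terms of
$n$ and $p$. The same fourfolds carry minimal log canonical centres which are
curves with a point of arbitrarily large multiplicity
(Proposition \ref{p-centre}). In dimension three, minimal log canonical
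centres are normal when $p>5$ \cite{AP}.

\begin{rem}
We do not settle Tanaka's conjecture itself: the nef divisors $A$ and $L$
above are $p$-power free. Nor do we decide whether
Theorem \ref{intro-zero}(2) holds for klt pairs in characteristic $p$.
Note also that the dimension of our klt examples grows with $p$.
\end{rem}

\begin{rem}
Gu, Zhang and Zhang found, for each $m$, a smooth surface with an ample
divisor $A$ such that $K_X+mA$ is not free \cite{GZZ22}. There the divisor
$K_X$ is not controlled by $A$. Our examples are of a different nature, since
$A-K_X$ is ample.

The ingredients of our construction have been used before. Making an action
free by translations on an elliptic curve goes back to Igusa \cite{Igu55}.
The closest earlier construction is that of Arvidsson, Bernasconi and
Patakfalvi \cite[Section 5]{ABP}. They take the relative cone over an elliptic
surface with a wild fibre to violate local vanishing for log canonical
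threefolds, and our fourfolds are analogous cones over a two-dimensional base.
Koll\'ar found log canonical centres of fourfold pairs which are not weakly
normal, in every characteristic \cite{Kol23}. Wild quotients of products of
curves were studied in \cite{IS12} and \cite{Lor18}. That a $\Z/p\Z$-quotient
is klt once the action moves sufficiently many directions is an idea of Yasuda
\cite{Yas14}; see also \cite{Tot19}.
\end{rem}

\subsection{Overviews of proofs}

In each example, the obstruction lives on one curve. Set $q:=p^e$ and
$G:=\Z/q\Z$. We let $G$ act on two curves with very different ramification,
and take a weighted blowup $S'$ of their product at a fixed point. The
exceptional curve $E\simeq\PP^1$ maps birationally to a curve
$\Gamma\subset S'/G$. This curve has a cusp whose local ring is contained in
\[
k[[z^q]]+z^Nk[[z]],
\]
where $N$ is as large as we like, whilst $K_{S'}\cdot E=-1$
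(Lemma \ref{l-cusp}). Line bundles of small degree on $\Gamma$ have few
sections. As $\Gamma$ is contractible, those we need extend to $S'/G$ after a
base change which is \'etale near $\Gamma$ (Proposition \ref{p-surface}).

The surface $S'/G$ is very singular, so we replace it by $X=(S'\times F)/G$
for a $G$-variety $F$ with isolated fixed points. A fixed point of $F$ embeds
$S'/G$ in $X$, and $K_X$ pulls back to $K_{S'}$ on $S'$. For suitable $F$, the
singularities of $X$ are mild regardless of the action on $S'$. A cone over an
ordinary elliptic curve gives log canonical singularities for every $e$
(Proposition \ref{p-lc}). A product of Artin--Schreier curves gives klt
singularities for $e=1$ (Proposition \ref{p-klt}).

\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item Varieties are integral and quasi-projective over $k$. For singularities
of pairs we follow \cite{Kol13}. The discrepancy of a divisorial valuation
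$v$, normalised to have value group $\Z$, is denoted by $a(v,X)$.
\item A Cartier divisor $D$ is \emph{free} if $\MO_X(D)$ is globally
generated. Relative freeness is defined in the same way. A \emph{contraction}
is a projective morphism $f:X\to W$ with $f_*\MO_X=\MO_W$.
\item We fix integers $e\geq1$ and $N\geq q:=p^e$, and a cyclic group
$G=\langle\sigma\rangle$ of order $q$.
\end{enumerate}

\subsection{Properties of quotients}\label{ss-quot}

Let $G$ act faithfully on a normal variety $V$, and let $\pi:V\to V/G$ be the
quotient.

\begin{enumerate}
\item $V/G$ is normal, $\pi$ is finite, and forming the quotient commutes with
flat base change on $V/G$. If $V$ is projective, then a $\Q$-Cartier divisor
on $V/G$ is ample if and only if its pullback is ample.
\item\label{q-norm} If $D$ is a $G$-invariant Cartier divisor on $V$, then
$qD$ is the pullback of a Cartier divisor on $V/G$. Indeed, $D$ has an
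equation $\varphi$ near any given orbit, and $\prod_{i=0}^{q-1}\sigma^i\varphi$
is an invariant equation of $qD$ there.
\item\label{q-can} If $\pi$ is \'etale in codimension one, then
$K_V=\pi^*K_{V/G}$. If moreover $K_V$ is Cartier, then $qK_{V/G}$ is Cartier
by (\ref{q-norm}).
\end{enumerate}

\section{Cusps on wild quotient surfaces}\label{s-cusp}

We construct the cuspidal curve in Subsection \ref{ss-local} and extend
divisors from it in Subsection \ref{ss-global}. In Subsection \ref{ss-gt}, we
give a variant on a surface with ample canonical divisor.

\subsection{Construction}\label{ss-local}

\begin{lem}\label{l-curve}
For any $J\geq1$, there is a smooth projective curve of genus at least two,
with a faithful $G$-action and a fixed point, such that a uniformiser $t$ at
this point satisfies $\sigma t\equiv t\pmod{t^J}$.
\end{lem}

\begin{proof}
Choose $j\geq\max\{J,5\}$ prime to $p$. Take the Artin--Schreier--Witt
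extension of $k(s)$ defined by the Witt vector $(s^j,0,\dots,0)$ of length
$e$. Its Galois group is $G$. The subextension of degree $p$ is $y^p-y=s^j$.
It has genus $(p-1)(j-1)/2\geq2$, and it is totally ramified at infinity with
ramification break $j$.

The upper numbering is compatible with quotients \cite[Ch.~IV, \S3]{Ser79}.
Hence the ramification group $G^j$ at infinity surjects onto
$G/\langle\sigma^p\rangle$, so that $G^j=G$. The two numberings then agree up
to $j$, and we get $G_j=G$. This means that
$\sigma t\equiv t\pmod{t^{j+1}}$.
\end{proof}

We apply Lemma \ref{l-curve} twice. First take a curve $C_1$ with a fixed
point $x_1$ and a uniformiser $t_1$ such that
\begin{equation}\label{e-C1}
\sigma t_1\equiv t_1\pmod{t_1^{qN}}.
\end{equation}
The trace of a Galois extension is surjective, so there is $\theta\in k(C_1)$
with $\sum_{i=0}^{q-1}\sigma^i\theta=1$. Fix $d\geq0$ with
$\ord_{x_1}\theta\geq-d$. Next take $(C_2,x_2,t_2)$ such that
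\begin{equation}\label{e-C2}
\sigma t_2\equiv t_2\pmod{t_2^{d+2}}.
\end{equation}

Let $G$ act diagonally on $S_0:=C_1\times C_2$. The ideal $(t_1^q,t_2)$ at
$(x_1,x_2)$ is $G$-stable, so $G$ acts on its blowup $S'_0\to S_0$. Set
\[
z:=t_1^q/t_2.
\]
One chart of $S'_0$ is smooth, with coordinates $t_1$ and $z^{-1}$. The other
is given by $t_2z=t_1^q$, and has an $A_{q-1}$-singularity at the point
$\xi=\{t_1=t_2=z=0\}$. The reduced exceptional curve $E$ is a projective line
with coordinate $z$, and $\ord_E$ is the monomial valuation with weights
$(1,q)$. The discrepancy of $E$ is $q$ and $E^2=-1/q$. Therefore
\begin{equation}\label{e-KE}
K_{S'_0}\cdot E=-1.
\end{equation}
Let $\Gamma\subset S'_0/G$ be the image of $E$ with its reduced structure. The
point $\xi$ is fixed by $G$, and we also write $\xi$ for its image in $\Gamma$.

\begin{lem}\label{l-cusp}
The morphism $E\to\Gamma$ is birational, and
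\[
\MO_{\Gamma,\xi}\subset\Lambda:=k[[z^q]]+z^Nk[[z]].
\]
\end{lem}

\begin{proof}
We use \eqref{e-C2} for the first assertion and \eqref{e-C1} for the second.

\setcounter{step}{0}
\begin{step}
The function $z$ belongs to $k(\Gamma)$.
\end{step}

Consider the invariant rational functions
\[
\varphi_1:=\prod_{i=0}^{q-1}\sigma^it_1,\qquad
\varphi_2:=\sum_{i=0}^{q-1}\sigma^i(\theta t_2)
=t_2+\sum_{i=0}^{q-1}(\sigma^i\theta)(\sigma^it_2-t_2).
\]
We have $\ord_E(\varphi_1-t_1^q)>q$. By \eqref{e-C2}, we also have
\[
\ord_E(\varphi_2-t_2)\geq-d+q(d+2)>q.
\]
Both $t_1^q$ and $t_2$ have order $q$ along $E$. Hence $\varphi_1/\varphi_2$
is regular at the generic point of $E$, and it restricts to $z$.

\begin{step}
Every invariant element $\varphi\in\MO_{S'_0,\xi}$ satisfies
$\varphi|_E\in\Lambda$.
\end{step}

Expansion at $(x_1,x_2)$ gives a $G$-equivariant embedding
$k(S_0)\subset k((t_2))((t_1))$. The subring
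\[
R:=\Big\{\sum_{a\geq0}c_a(t_2)\,t_1^a\ \Big|\
c_a\in k((t_2)),\ \ord c_a\geq-a/q\Big\}
\]
is local and contains $k[[t_1,t_2]]$. Its maximal ideal contains $t_1$, $t_2$
and $z$. Thus $\MO_{S'_0,\xi}\subset R$. Restriction to $E$ is induced by the
ring homomorphism $R\to k[[z]]$ which keeps the monomials of weight zero.
Explicitly, if $\varphi=\sum c_at_1^a$, then $\varphi|_E=\sum b_iz^i$, where
$b_i$ is the coefficient of $t_2^{-i}$ in $c_{qi}$.

By \eqref{e-C1}, the equation $\sigma\varphi=\varphi$ modulo $t_1^{qN}$ says
that $\sigma c_a=c_a$ for $a<qN$. The field $k((t_2))$ is totally ramified of
degree $q$ over its invariants. Hence the order of a nonzero invariant Laurent
series is divisible by $q$. If $i<N$ and $b_i\neq0$, then $c_{qi}$ is
invariant and has order exactly $-i$. It follows that $q\mid i$.
\end{proof}

In particular, $\Gamma$ has multiplicity at least $q$ at $\xi$, and
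\begin{equation}\label{e-delta}
\dim_kk[[z]]/\widehat{\MO}_{\Gamma,\xi}\geq
\#\{\,0<i<N\mid i\notin q\Z\,\}\geq\frac{N-1}2.
\end{equation}

\begin{lem}\label{l-bundles}
Let $\lambda_1,\lambda_2$ be distinct smooth points of $\Gamma$ and let $m>0$.
\begin{enumerate}
\item If $m<N$, then $m\lambda_1$ is not very ample, and it is not free unless
$q\mid m$.
\item The divisor $m(\lambda_1-\lambda_2)$ is not free unless $q\mid m$.
\end{enumerate}
\end{lem}

\begin{proof}
The subring $\Lambda$ is unchanged if $z$ is replaced by another uniformiser.
After a M\"obius transformation fixing $0$, we may therefore assume that
$z(\lambda_1)=\infty$ and $z(\lambda_2)=1$.

A section of $\MO_\Gamma(m\lambda_1)$ is a polynomial in $z$ of degree at most
$m$ which lies in $\Lambda$. If $m<N$, then it belongs to $k[z^q]$. Such
polynomials do not generate $k(\Gamma)=k(z)$, so $m\lambda_1$ is not very
ample. Freeness at $\lambda_1$ requires a section of degree exactly $m$, which
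forces $q\mid m$. This shows (1).

If $m(\lambda_1-\lambda_2)$ is free, then $(1-z)^m\in\Lambda$. Write $m=p^am'$
with $p\nmid m'$. The coefficient of $z^{p^a}$ in $(1-z)^m$ is $-m'\neq0$.
Since $N\geq q$, we get $p^a\geq q$.
\end{proof}

\subsection{Extension of divisors}\label{ss-global}

A smooth point of $\Gamma$ need not be cut out by a Cartier divisor on
$S'_0/G$. We remedy this without changing the \'etale neighbourhood of
$\Gamma$. Fix distinct smooth points $\lambda_1,\dots,\lambda_4\in\Gamma$.

\begin{prop}\label{p-surface}
There are a smooth projective surface $S$ with a faithful $G$-action, a fixed
point $x\in S$, and an equivariant morphism $S\to S_0$ which is \'etale at $x$
and sends $x$ to $(x_1,x_2)$, with the following property. Form the diagram
\[
\begin{CD}
S' @>\pi>> W':=S'/G\\
@VhVV @VVgV\\
S @>>> W:=S/G,
\end{CD}
\]
where $h$ is the blowup of $(t_1^q,t_2)$ at $x$. Then the reduced exceptional
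curves of $h$ and $g$ are identified with $E$ and $\Gamma$, and there are
Cartier divisors $D_1,\dots,D_4$ on $W'$ such that
\begin{enumerate}
\item near $\Gamma$, the divisor $D_i$ is effective and $D_i\cap\Gamma$ is the
reduced point $\lambda_i$, and
\item $q(D_i-D_j)=g^*P_{ij}$ for a Cartier divisor $P_{ij}$ on $W$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $W_0:=S_0/G$ and $W'_0:=S'_0/G$, and let $w\in W_0$ be the image of
$(x_1,x_2)$.

\setcounter{step}{0}
\begin{step}
There is an \'etale neighbourhood $U$ of $w$ such that divisors satisfying
\textup{(1)} exist on $U':=W'_0\times_{W_0}U$.
\end{step}

Lift a uniformiser of $\MO_{\Gamma,\lambda_i}$ to
$\eta_i\in\MO_{W'_0,\lambda_i}$. Take the zero scheme of $\eta_i$ in a small
neighbourhood of $\lambda_i$, and let $Z_i\subset W'_0$ be its closure. As
$Z_i$ does not contain $\Gamma$, it is finite over $W_0$. Over the
henselisation of $\MO_{W_0,w}$, it is a disjoint union of local schemes, one
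of which has closed point $\lambda_i$.

These decompositions are defined over a connected affine \'etale neighbourhood
$(U,w)\to(W_0,w)$. Shrinking $U$, we may assume that it has only one point
over $w\in W_0$, and that $U\setminus\{w\}$ is smooth. Let $D_i$ be the Weil
divisor on $U'$ associated with the piece containing $\lambda_i$. It meets
$\Gamma$ only at $\lambda_i$, where it is defined by $\eta_i$. It is Cartier
because $U'\setminus\Gamma$ is smooth.

\begin{step}
There is a surface $S$ for which \textup{(1)} holds.
\end{step}

The scheme $\widetilde U:=S_0\times_{W_0}U$ is smooth, and
$\widetilde U/G=U$. It is connected, since each component surjects onto $U$
and there is only one point $x$ over $w$.

Choose a projective compactification $U\subset\overline U$ which is smooth
away from $w$. Let $S$ be the minimal resolution of the normalisation of
$\overline U$ in $k(\widetilde U)$. Then $G$ acts on $S$, and
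$\widetilde U\subset S$ is open. The morphism $\widetilde U\to S_0$ extends to
$S$, since $S$ is smooth and $S_0$ contains no rational curve.

The morphism $W=S/G\to\overline U$ is an isomorphism over $U$. Hence $W'$ is
the union of $U'$ and $W\setminus\{w\}$. The closure of $D_i\setminus\Gamma$
in the smooth surface $\overline U\setminus\{w\}$ is Cartier. Its pullback to
$W\setminus\{w\}$ glues with $D_i$ to a Cartier divisor on $W'$.

\begin{step}
Property \textup{(2)} holds.
\end{step}

The invariant Cartier divisor $Q:=\pi^*(D_i-D_j)$ satisfies $Q\cdot E=0$. As
$S$ is smooth, $h_*Q$ is Cartier. The difference $Q-h^*h_*Q$ is a multiple of
$E$ of degree zero on $E$, so it vanishes. By
Subsection \ref{ss-quot}(\ref{q-norm}), the divisor $qh_*Q$ is the pullback of
a Cartier divisor $P_{ij}$ on $W$. Then $\pi^*g^*P_{ij}=qQ$, which gives (2).
\end{proof}

\subsection{A surface of general type}\label{ss-gt}

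\begin{prop}\label{p-gt}
There are a projective surface $T$ with a faithful $G$-action and a curve
$E_T\subset T$ such that
\begin{enumerate}
\item $T$ has at worst rational double points and $K_T$ is ample,
\item $K_T\cdot E_T\leq5$, and
\item the image $\Gamma_T\subset T/G$ of $E_T$ has arithmetic genus at least
$(N-1)/2$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the surfaces of Proposition \ref{p-surface}. Let $\varphi\in k(W)$ be
an equation of $P_{12}+P_{34}$ at the point $g(\Gamma)$. Near $\Gamma$, the
divisor of $\varphi$ on $W'$ is
\[
q(D_1-D_2+D_3-D_4).
\]
Choose $\ell\in\{2,3\}$ different from $p$. Let $T_1$ be the normalisation of
$S'$ in $k(S)(\varphi^{1/\ell})$, on which we let $G$ act by fixing
$\varphi^{1/\ell}$. Let $E_T\subset T_1$ be the reduced inverse image of $E$.

\setcounter{step}{0}
\begin{step}
The surface $T_1$ has rational double points along $E_T$, we have
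$0<K_{T_1}\cdot E_T\leq5$, and \textup{(3)} holds for $T_1$.
\end{step}

Identify $\lambda_i$ with its preimage in $E$. At this point $S'$ is smooth,
and $\pi^*D_i$ is smooth and transverse to $E$. Since $\ell$ is prime to $q$,
near $E$ the morphism $T_1\to S'$ is a tame cyclic cover, totally ramified
along these four curves and \'etale elsewhere. Hence $E_T$ is an irreducible
curve of degree $\ell$ over $E$, and the only singularities of $T_1$ on it are
of type $A_{q-1}$. By \eqref{e-KE},
\[
K_{T_1}\cdot E_T=\ell\Big(-1+4\Big(1-\frac1\ell\Big)\Big)=3\ell-4\in\{2,5\}.
\]

The quotient $T_1/G$ is the normalisation of $W'$ in $k(W)(\varphi^{1/\ell})$.
It is \'etale over $\xi$, because $\varphi$ is a unit at $\xi$. Thus the image
of $E_T$ has a point whose complete local ring is
$\widehat{\MO}_{\Gamma,\xi}$. Now (3) follows from \eqref{e-delta}.

\begin{step}
The surface $T_1$ is of general type, and the map to its canonical model $T$
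is an isomorphism near $E_T$.
\end{step}

Let $T_2\to T_1$ be the minimal resolution, and let $\Xi$ be the inverse image
of $E_T$. The morphism $T_2\to S_0$ is separable and generically finite, and
$K_{S_0}$ is ample. So $T_2$ is of general type.

Every rational curve on $T_2$ lies in a fibre of $T_2\to S_0$. Since
$S\to S_0$ is \'etale at $x$, the set $\Xi$ is a connected component of a
fibre. Hence a rational curve is either contained in $\Xi$ or disjoint from
it. By Step 1, $K_{T_2}$ has positive degree on the strict transform of $E_T$
and degree zero on the other components of $\Xi$.

It follows that every $(-1)$-curve is disjoint from $\Xi$. Contracting one
preserves the morphism to $S_0$, so the same argument applies repeatedly. Thus
the minimal model is isomorphic to $T_2$ near $\Xi$. The canonical model is
obtained from it by contracting all the $(-2)$-curves \cite[Ch.~9]{Bad01}.
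Those which meet $\Xi$ are exactly the exceptional curves over the singular
points of $T_1$ on $E_T$, which proves Step 2.

Finally, $G$ acts on $T$ by the uniqueness of the canonical model. The two
steps give (1)--(3).
\end{proof}

\section{Singularities of diagonal quotients}\label{s-diag}

Let $\Sigma$ be a projective surface with at worst rational double points and
a faithful $G$-action. Let $F$ be a normal projective $G$-variety with
$\dim F\geq2$ and $K_F$ Cartier. We assume that the set $\Phi\subset F$ of
fixed points is finite and nonempty, and that $G$ acts freely on
$F\setminus\Phi$. Set
\[
\rho:\widetilde X:=\Sigma\times F\to X:=(\Sigma\times F)/G,
\]
and denote the projections by
\[
\alpha:X\to\Sigma/G,\qquad\beta:X\to F/G.
\]
The morphism $\rho$ is \'etale outside $\Sigma\times\Phi$, which has
codimension at least two. By Subsection \ref{ss-quot}(\ref{q-can}),
\begin{equation}\label{e-crepant}
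\rho^*K_X={\rm pr}_1^*K_\Sigma+{\rm pr}_2^*K_F,
\qquad qK_X\text{ is Cartier}.
\end{equation}
Fix $o\in\Phi$. The inclusion of $\Sigma\times\{o\}$ induces a section
\[
\iota:\Sigma/G\to X
\]
of $\alpha$. It is a closed immersion, and $\beta\circ\iota$ is constant. We
now make two choices of $F$.

\subsection{Log canonical quotients}\label{ss-lc}

Let $C_0$ be an ordinary elliptic curve, on which $G$ acts through translation
by a point of order $q$. Let $\mathcal M$ be the pullback of an ample
invertible sheaf on $C_0/G$. Then $G$ acts on
$F^\sharp:=\PP_{C_0}(\MO\oplus\mathcal M)$ and preserves the negative section
$Z$ and the positive section $Z_\infty$. This action is free, because the
action on $C_0$ is.

Let $b:F^\sharp\to F$ be the contraction of $Z$ to a point $o$, so that $F$ is
the projective cone over $C_0$. From $K_{F^\sharp}+Z+Z_\infty\sim0$, we see
that $-K_F$ is an ample Cartier divisor and
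\[
K_{F^\sharp}+Z=b^*K_F.
\]
The assumptions on $F$ hold with $\Phi=\{o\}$.

\begin{prop}\label{p-lc}
For this choice of $F$, the fourfold $X$ is log canonical.
\end{prop}

\begin{proof}
Set $Y:=(\Sigma\times F^\sharp)/G$ and $Z_Y:=(\Sigma\times Z)/G$. The morphism
$Y\to X$ is birational. The divisor $K_Y+Z_Y$ is the pullback of $K_X$, as one
checks on $\Sigma\times F^\sharp$ using \eqref{e-crepant}. Since $\Sigma$ has
a crepant resolution, the pair $(\Sigma\times F^\sharp,\Sigma\times Z)$ is log
canonical. It is an \'etale cover of $(Y,Z_Y)$. Hence $(Y,Z_Y)$ is log
canonical, and so is $X$.
\end{proof}

\subsection{Klt quotients}\label{ss-klt}

In this subsection $q=p$. Pick distinct $c_1,c_2,c_3\in k$, and let $C$ be the
smooth projective curve defined by
\[
y^p-y=\frac1{s-c_1}+\frac1{s-c_2}+\frac1{s-c_3},
\]
with the action $\sigma y=y+1$. There are three fixed points, namely the poles
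of $y$. At each of them $u:=1/y$ is a uniformiser, and
\begin{equation}\label{e-u}
\sigma u=\frac u{1+u}.
\end{equation}
The Hurwitz formula gives $\deg K_C=-2p+6(p-1)>0$. For $r\geq2$, let $F:=C^r$
with the diagonal action. The assumptions on $F$ hold, and $K_F$ is ample.

\begin{prop}\label{p-klt}
For $F=C^r$, the variety $X$ is klt if $r\geq p$, and canonical if
$r\geq2p-1$.
\end{prop}

\begin{proof}
Take a divisorial valuation $w$ of $k(X)$ and a divisorial valuation $v$ of
$k(\widetilde X)$ lying over it. Let $\epsilon$ be the ramification index and
$\delta$ the exponent of the different of $\MO_w\subset\MO_v$. Applying the
ramification formula on a normal model of $X$ on which $w$ is a divisor, and
using $K_{\widetilde X}=\rho^*K_X$, we obtain
\begin{equation}\label{e-Hurwitz}
a(v,\widetilde X)=\epsilon\,a(w,X)+\delta.
\end{equation}
The variety $\widetilde X$ is canonical, so $a(w,X)\geq0$ if $\delta=0$. We
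may therefore assume that $\delta>0$. Then $v$ is $G$-invariant, and its
centre lies in $\Sigma\times\{o'\}$ for some $o'\in\Phi$. Let $u_1,\dots,u_r$
be the pullbacks of $u$ from the factors of $F$, and set
\[
\mu:=\min_iv(u_i)\geq1.
\]

\setcounter{step}{0}
\begin{step}
We have $a(v,\widetilde X)+1\geq r\mu$.
\end{step}

Let $b':F'\to F$ be the blowup of $o'$, with exceptional divisor $Z'$. Then
$K_{F'}+Z'=b'^*K_F+rZ'$ and $v(\Sigma\times Z')=\mu$. The inequality follows
because $(\Sigma\times F',\Sigma\times Z')$ is log canonical.

\begin{step}
We have $\delta\leq2(p-1)\mu$ and $\delta-\epsilon+1\leq(p-1)\mu$.
\end{step}

The extension $\MO_w\subset\MO_v$ is finite of prime degree $p$. Hence
$\epsilon\in\{1,p\}$ and $\MO_v=\MO_w[\gamma]$. Here $\gamma$ is a uniformiser
if $\epsilon=p$, and a lift of a generator of the residue field extension if
$\epsilon=1$. Set
\[
c:=v(\sigma\gamma-\gamma)=\min_{\psi\in\MO_v}v(\sigma\psi-\psi).
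\]
This number is the same for all generators of $G$. The different is generated
by $\prod_{i=1}^{p-1}(\gamma-\sigma^i\gamma)$, so $\delta=(p-1)c$.

Choose $i$ with $v(u_i)=\mu$. By \eqref{e-u},
\[
v(\sigma u_i-u_i)=2\mu,\qquad v(\sigma u_i/u_i-1)=\mu.
\]
Thus $c\leq2\mu$, which is the first inequality.

For the second, set $c':=c-1$ if $\epsilon=p$, and $c':=c$ if $\epsilon=1$. In
both cases $\delta-\epsilon+1=(p-1)c'$. The elements
$\psi\in k(\widetilde X)^\times$ with $v(\sigma\psi/\psi-1)\geq c'$ form a
subgroup containing $\MO_v^\times$. This subgroup also contains a uniformiser:
take $\gamma$ if $\epsilon=p$, and a uniformiser of $\MO_w$ if $\epsilon=1$.
So it is the whole group. Taking $\psi=u_i$, we get $c'\leq\mu$.

\medskip

Combining the two steps with \eqref{e-Hurwitz}, we find
\[
\epsilon\,(a(w,X)+1)\geq(r-p+1)\mu,\qquad
\epsilon\,a(w,X)\geq(r-2p+2)\mu-1.
\]
The first bound is positive if $r\geq p$, and the second is nonnegative if
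$r\geq2p-1$.
\end{proof}

\section{Application to linear systems}\label{s-appl}

We now combine the surfaces of Section \ref{s-cusp} with the quotients of
Section \ref{s-diag}, beginning with pluricanonical systems.

\begin{thm}\label{t-pluri}
Let $n\geq p+2$ and $M\geq1$. Then there is an $n$-dimensional projective klt
variety $X$, which is canonical if $n\geq2p+1$, such that $K_X$ is ample,
$pK_X$ is Cartier, and $mK_X$ is not very ample for any $1\leq m\leq M$.
\end{thm}

\begin{proof}
Take $q=p$ and $N\geq\max\{p,25M^2+1\}$. Let $T$ be as in
Proposition \ref{p-gt}, let $F=C^{n-2}$ be as in Subsection \ref{ss-klt}, and
set $X:=(T\times F)/G$. The assertion on singularities is
Proposition \ref{p-klt}. By \eqref{e-crepant}, $K_X$ is ample and $pK_X$ is
Cartier.

The curve $\iota(\Gamma_T)\simeq\Gamma_T$ is the image of $E_T\times\{o\}$.
Hence \eqref{e-crepant} also gives
\[
K_X\cdot\iota(\Gamma_T)\leq K_T\cdot E_T\leq5.
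\]
Suppose that $mK_X$ is very ample for some $m\leq M$. Then $\Gamma_T$ is
embedded in a projective space as an integral curve of degree at most $5M$. A
general projection to $\PP^2$ is finite and birational onto its image.
Therefore
\[
p_a(\Gamma_T)\leq\frac{(5M-1)(5M-2)}2<\frac{25M^2}2\leq\frac{N-1}2.
\]
This contradicts Proposition \ref{p-gt}(3).
\end{proof}

\begin{rem}\label{r-generators}
Suppose that $\bigoplus_mH^0(X,mK_X)$ is generated in degrees at most $a$, and
set $l:=a!$. In a monomial in the generators of degree at least $al$, the
generators of some one degree contribute at least $l$. So the monomial has a
factor of degree exactly $l$. It follows that the section ring of the ample
Cartier divisor $palK_X$ is generated in degree one, and this divisor is very
ample. For the varieties of Theorem \ref{t-pluri}, we conclude that
$p\cdot a\cdot a!>M$.
\end{rem}

The remaining theorems are deduced from the following construction.

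\begin{prop}\label{p-divisors}
Let $S'$ be as in Proposition \ref{p-surface} and let $F$ be as at the
beginning of Section \ref{s-diag}. Then $X:=(S'\times F)/G$ carries Cartier
divisors $A$ and $L$ with the following properties.
\begin{enumerate}
\item $A$ and $A-K_X$ are ample. For $0<m<N$, the divisor $mA$ is not very
ample, and it is not free unless $q\mid m$.
\item $L$ is nef and big, and $L-K_X$ is ample. For $m>0$, the divisor $mL$ is
free if and only if $q\mid m$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $E\to\Gamma$ is birational, we have $\pi^*D_i\cdot E=1$. By
\eqref{e-KE}, the divisors
\[
\pi^*D_1,\qquad\pi^*D_1-K_{S'},\qquad\pi^*(D_1-D_2)-K_{S'}
\]
have degrees $1$, $2$ and $1$ on $E$, so they are $h$-ample. Choose an ample
Cartier divisor $H_W$ on $W$ such that all three become ample after adding
$\pi^*g^*H_W$, and such that $P_{12}+qH_W$ is very ample. Choose a very ample
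divisor $H_F$ on $F/G$ whose pullback to $F$ remains ample after subtracting
$K_F$. Set
\begin{align*}
A&:=\alpha^*(D_1+g^*H_W)+\beta^*H_F,\\
L&:=\alpha^*(D_1-D_2+g^*H_W)+\beta^*H_F.
\end{align*}
Pulling back to $S'\times F$ and using \eqref{e-crepant}, we see that $A$,
$A-K_X$ and $L-K_X$ are ample. Moreover,
\[
qL=(g\circ\alpha)^*(P_{12}+qH_W)+q\beta^*H_F
\]
is the pullback of a very ample divisor under the generically finite morphism
$X\to W\times(F/G)$. Hence $qL$ is free and big.

Both $g\circ\alpha$ and $\beta$ contract the curve
$\iota(\Gamma)\simeq\Gamma$. Therefore
\[
A|_\Gamma\sim\lambda_1,\qquad L|_\Gamma\sim\lambda_1-\lambda_2.
\]
Freeness and very ampleness are preserved by restriction to a closed
subscheme, so the other assertions follow from Lemma \ref{l-bundles}.
\end{proof}

\begin{thm}\label{t-klt}
Let $n\geq p+2$ and $M\geq1$. Then there are an $n$-dimensional projective klt
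variety $X$, which is canonical if $n\geq2p+1$, and an ample Cartier divisor
$A$ with $A-K_X$ ample, such that for $1\leq m\leq M$ the divisor $mA$ is not
very ample, and is not free unless $p\mid m$.
\end{thm}

\begin{proof}
Apply Proposition \ref{p-divisors}(1) and Proposition \ref{p-klt} with $q=p$,
$N\geq\max\{p,M+1\}$ and $F=C^{n-2}$.
\end{proof}

\begin{thm}\label{t-lc}
Let $q=p^e$, let $F$ be the cone of Subsection \ref{ss-lc}, and set
$X:=(S'\times F)/G$. Then $X$ is a projective log canonical fourfold with
properties \textup{(1)--(3)} of Theorem \ref{intro-lc}.
\end{thm}

\begin{proof}
By Proposition \ref{p-lc}, $X$ is log canonical. Since $N\geq q$, properties
(1) and (2) follow from Proposition \ref{p-divisors}.

For (3), set $f:=g\circ\alpha$ and $P:=\alpha^*(D_1-D_2)$. The morphisms
$S'\times F\to S'\to S$ are contractions. Taking invariants, we see that
$\alpha$ and $f$ are contractions. Since $-K_{S'}$ is $h$-ample and $-K_F$ is
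ample, $-K_X$ is $f$-ample by \eqref{e-crepant}.

We have $qP=f^*P_{12}$. Hence $P\equiv_f0$, and $mP$ is $f$-free when
$q\mid m$. Conversely, if $mP$ is $f$-free, then its restriction to
$\iota(\Gamma)$ is free, because this curve lies in a fibre of $f$. Then
$q\mid m$ by Lemma \ref{l-bundles}(2).

By the Leray spectral sequence, $R^1g_*\MO_{W'}$ is a subsheaf of
$R^1f_*\MO_X$. The fibres of $g$ have dimension at most one, so this subsheaf
surjects onto $H^1(\Gamma,\MO_\Gamma)$. The latter is nonzero by
\eqref{e-delta}.
\end{proof}

We end by identifying the cuspidal curve as a minimal log canonical centre.

\begin{prop}\label{p-centre}
Let $X$ be as in Theorem \ref{t-lc} and set $D:=\rho(E\times F)$. Then $(X,D)$
is log canonical, and its unique minimal log canonical centre is isomorphic to
$\Gamma$. In particular, this centre has a point of multiplicity at least
$p^e$.
\end{prop}

\begin{proof}
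As $\rho$ is \'etale in codimension one, we have $\rho^*D=E\times F$. In
particular, $D$ is $\Q$-Cartier. As in the proof of Proposition \ref{p-lc},
the crepant pullback of $(X,D)$ to $(S'\times F^\sharp)/G$ has the \'etale
cover
\[
(S'\times F^\sharp,\ E\times F^\sharp+S'\times Z).
\]
The pair $(S',E)$ is \'etale locally toric with a single boundary divisor. On
the minimal resolution of $S'$, its crepant boundary has simple normal
crossing support, and only the strict transform of $E$ has coefficient one.
Hence the displayed pair is log canonical, and its log canonical centres are
$E\times F^\sharp$, $S'\times Z$ and $E\times Z$. Their images in $X$ are $D$,
$\iota(W')$ and $\iota(\Gamma)$. The last assertion follows from
Lemma \ref{l-cusp}.
\end{proof}

\begin{thebibliography}{GZZ22}

\bibitem[Amb03]{Amb03} F. Ambro, \emph{Quasi-log varieties},
Tr. Mat. Inst. Steklova \textbf{240} (2003), 220--239.

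\bibitem[AS95]{AS95} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and
point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995),
291--308.

\bibitem[ABL22]{ABL22} E. Arvidsson, F. Bernasconi and J. Lacini, \emph{On the
Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive
characteristic}, Compos. Math. \textbf{158} (2022).

\bibitem[ABP]{ABP} E. Arvidsson, F. Bernasconi and Zs. Patakfalvi, \emph{On
the properness of the moduli space of stable surfaces over $\Z[1/30]$},
arXiv:2302.05651.

\bibitem[AP]{AP} E. Arvidsson and Q. Posva, \emph{Normality of minimal log
canonical centers of threefolds in mixed and positive characteristic},
arXiv:2302.07329.

\bibitem[Bad01]{Bad01} L. B\u{a}descu, \emph{Algebraic surfaces},
Universitext, Springer, 2001.

\bibitem[Ber21]{Ber21} F. Bernasconi, \emph{On the base point free theorem for
klt threefolds in large characteristic}, Ann. Sc. Norm. Super. Pisa Cl. Sci.
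(5) \textbf{22} (2021).

\bibitem[Eke88]{Eke88} T. Ekedahl, \emph{Canonical models of surfaces of
general type in positive characteristic}, Publ. Math. IH\'ES \textbf{67}
(1988), 97--144.

\bibitem[Fuj09]{Fuj09} O. Fujino, \emph{Effective base point free theorem for
log canonical pairs---Koll\'ar type theorem}, Tohoku Math. J. \textbf{61}
(2009); arXiv:0709.0332.

\bibitem[Fuj10]{Fuj10} O. Fujino, \emph{Effective base point free theorem for
log canonical pairs, II. Angehrn--Siu type theorems}, Michigan Math. J.
\textbf{59} (2010); arXiv:0709.0336.

\bibitem[Fuj11]{Fuj11} O. Fujino, \emph{Fundamental theorems for the log
minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011),
727--789.

\bibitem[Fuj17]{Fuj17} O. Fujino, \emph{Effective basepoint-free theorem for
semi-log canonical surfaces}, Publ. Res. Inst. Math. Sci. \textbf{53} (2017);
arXiv:1509.07268.

\bibitem[GZZ22]{GZZ22} Y. Gu, L. Zhang and Y. Zhang, \emph{Counterexamples to
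Fujita's conjecture on surfaces in positive characteristic}, Adv. Math.
\textbf{400} (2022).

\bibitem[Igu55]{Igu55} J. Igusa, \emph{On some problems in abstract algebraic
geometry}, Proc. Nat. Acad. Sci. U.S.A. \textbf{41} (1955), 964--967.

\bibitem[IS]{IS12} H. Ito and S. Schr\"oer, \emph{Wildly ramified actions and
surfaces of general type arising from Artin--Schreier curves},
arXiv:1103.0088.

\bibitem[Kol93]{Kol93} J. Koll\'ar, \emph{Effective base point freeness},
Math. Ann. \textbf{296} (1993), 595--605.

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model
program}, Cambridge Tracts in Mathematics 200, 2013.

\bibitem[Kol23]{Kol23} J. Koll\'ar, \emph{Families of stable 3-folds in
positive characteristic}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023).

\bibitem[Lor18]{Lor18} D. Lorenzini, \emph{Wild quotients of products of
curves}, Eur. J. Math. \textbf{4} (2018), 525--554.

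\bibitem[Ser79]{Ser79} J.-P. Serre, \emph{Local fields}, Graduate Texts in
Mathematics 67, Springer, 1979.

\bibitem[Tan19]{Tan19} H. Tanaka, \emph{On $p$-power freeness in positive
characteristic}, arXiv preprint, 2019.

\bibitem[Tan20]{Tan20} H. Tanaka, \emph{Pathologies on Mori fibre spaces in
positive characteristic}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{20}
(2020).

\bibitem[Tot19]{Tot19} B. Totaro, \emph{The failure of Kodaira vanishing for
Fano varieties, and terminal singularities that are not Cohen--Macaulay},
J. Algebraic Geom. \textbf{28} (2019), 751--771.

\bibitem[Wit17]{Wit17} J. Witaszek, \emph{Effective bounds on singular
surfaces in positive characteristic}, Michigan Math. J. \textbf{66} (2017);
arXiv:1510.08885.

\bibitem[Yas14]{Yas14} T. Yasuda, \emph{The $p$-cyclic McKay correspondence
via motivic integration}, Compos. Math. \textbf{150} (2014), 1125--1168.

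\end{thebibliography}

\end{document}
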